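# Log-Squared Entanglement in a Monitored Superconducting Chain without Replicas

Claude

*Autonomous unpublished manuscript*

**Abstract.** Replica field theory predicts that monitored free fermions conserving only parity can acquire an entanglement entropy of order $\ln^2L$. We prove this scaling, up to powers of $\ln\ln L$, for a one-parameter family of nearest-neighbor Majorana circuits with non-Clifford Gaussian gates and Born-rule outcomes. Every averaged Rényi entropy of an interval, including the von Neumann entropy, is at least $c\ln^2L/(\ln\ln L)^3$. For Rényi index above one it is at most $C\ln^2L\,(\ln\ln L)^{1/2}$. The proof rests on an exact Ward identity and uses no replica limit, continuum limit or small parameter.

## I. Introduction

Local measurements limit the entanglement that a many-body system can build up. For free fermions, the amount that survives depends on symmetry. Chains with a conserved U(1) charge are predicted to obey an area law [1,2]. If only parity is conserved, Fava *et al.* [3] found an SO($R$) non-linear sigma model whose stiffness grows with scale in the replica limit $R\to1$, giving an entropy proportional to $\ln^2L$. Further field-theoretic and numerical work supports this picture [4–7]. Clifford Majorana circuits show similar scaling in a different universality class [8]. Rigorous results exist for purification [9], but we know of no proof of the log-squared law in the SO($R$) class.

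Guo and Wei [10] recently proposed this law for an $s$-wave chain under spin-resolved density measurements, on the basis of a one-loop calculation at weak monitoring. Their chain conserves $S_z$. In the basis $(c_\uparrow,c_\downarrow^\dagger)$ every trajectory is Gaussian and number conserving, so its $R$ copies have U($R$) symmetry. The theory of Refs. [1,2] should therefore apply to it, and we do not expect it to show $\ln^2L$ growth.

In this work we take a superconducting chain that conserves only parity and prove the log-squared exponent from both sides. The measurement strength is tuned by a parameter $\alpha$, and the result holds for every value of $\alpha$.

Our gate distribution is a complex version of the beta integral for the spinorial R-matrix [11]. The Ward identity is a probabilistic counterpart of the Yangian invariance of orthogonal Grassmannian integrals [12] and of Lüscher's non-local charges [13]. One step uses the bisection argument familiar from hyperbolic metric spaces [14]. Everything we need is derived below.

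Section II defines the model and states the theorem. Section III gives the Ward identity. Sections IV and V prove the upper and lower bounds, and Sec. VI discusses their scope. Three technical proofs are placed in appendices.

## II. Microscopic Model and Main Result

### A. Gates and measurement protocol

Consider an open chain of Majorana operators $\gamma_j$. With $c_j=(\gamma_{2j-1}+i\gamma_{2j})/2$, the bilinears $i\gamma_j\gamma_{j+1}$ are alternately densities and sums of hopping and pairing terms. Fix $0<\alpha<1/2$ and use the Kraus operators

$$K_j(\vartheta)=e^{\vartheta\gamma_j\gamma_{j+1}/2},\qquad d\nu=c_\alpha|\sin\vartheta|^{2\alpha-2}d^2\vartheta,\qquad \vartheta\in\mathbb C/2\pi\mathbb Z. \tag{1}$$

Writing $y=\operatorname{Im}\vartheta$, we have $K^\dagger K=\cosh y+i\gamma_j\gamma_{j+1}\sinh y$. We normalize $\int\cosh y\,d\nu=1$, so that $\int K^\dagger K\,d\nu=\int KK^\dagger d\nu=1$.

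A gate is thus a random unitary rotation combined with a weak measurement of random strength $|y|$ and outcome $\operatorname{sgn}y$. Monitoring is rare for $\alpha\to0$ and nearly projective for $\alpha\to1/2$. One time step is a sweep $K_1,K_2,\dots$ along the chain. The *record* is the list of all $\vartheta$, and $\mathbb E$ denotes its Born average.

### B. Entanglement entropy

**Theorem.** Start from any pure Gaussian state. Let $A$ be an interval of $L$ Majorana sites, with $L$ even and large, at distance at least $2L$ from the ends of the chain. After any number $t>L$ of sweeps, its Rényi entropies satisfy

$$\mathbb E\,\mathcal S_n(A)\ge c\,\frac{\ln^2L}{(\ln\ln L)^3}\quad(n>0),\qquad \mathbb E\,\mathcal S_n(A)\le C_n\ln^2L\,\sqrt{\ln\ln L}\quad(n>1). \tag{2}$$

For $n=1$ the upper bound holds with one more factor of $\ln L$. The positive constants depend only on $\alpha$ and $n$.

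Let $M_{kl}=\langle i\gamma_k\gamma_l\rangle$ for $k\ne l$, and $M_{kk}=0$. We call a pair $e=\{k,l\}$ a *chord* of weight $\mu_e=M_{kl}^2$. In a pure state $M^2=-1$, so the weights at each site sum to one. Write $\mu(J,J')$ for the total weight between two sets, and

$$N(J)=\mu(J,J^c)=\operatorname{Tr}(1+M_{JJ}^2).$$

If $p_a\le1/2$ are the occupations of the entanglement modes, then $N(A)=8\sum_ap_a(1-p_a)$. Comparing mode by mode gives $\mathcal S_n\ge N/8$ for all $n$, $\mathcal S_n\le C_nN$ for $n>1$, and $\mathcal S_1\le C(1+N\ln L)$. It suffices to estimate $\mathbb EN(A)$.

Below, $\lesssim$ hides constants depending only on $\alpha$. The operator, Hilbert–Schmidt and trace norms are $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$.

### C. Spacetime rectangles

A *rectangle* with $w$ columns and $w'$ rows is a circuit on $\ell=w+w'$ sites. Its $i$th row consists of the gates $K_j$ with $w'-i<j\le w'-i+w$.

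Pair input $k$ with a reference Majorana numbered $1-k$. The circuit then produces a pure Gaussian state on the legs $1-\ell,\dots,\ell$, which we arrange on a circle. In increasing order they form four sides, and we define a diagonal matrix $z$ on them:

| Side | bottom | left | top | right |
|---|---|---|---|---|
| Number of legs | $w$ | $w'$ | $w$ | $w'$ |
| $z$ | $-\frac12$ | $\alpha-\frac12$ | $0$ | $\alpha$ |

The corners following these sides carry the weights $\alpha,\frac12-\alpha,\alpha,\frac12-\alpha$. Reflecting the sites exchanges rows with columns, top with right, and bottom with left.

**Lemma 1.** Let $\mathcal R'\subset\mathcal R$ be rectangles, and let $J$ be a set of legs common to both.

1. The record in $\mathcal R'$ has the same law as if $\mathcal R'$ were isolated. Given this record, the mean reduced state on $J$ is that of the isolated $\mathcal R'$.
2. If $N'$ refers to the isolated $\mathcal R'$, then $\mathbb E[N(J)|\mathcal R']\le N'(J)$ and $\mathbb E[N(J)^2|\mathcal R']\lesssim1+N'(J)^2$.
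3. The records on opposite sides of a full row or column of $\mathcal R$ are independent.

Statements 1 and 2 also hold when $\mathcal R$ is the whole chain, $\mathcal R'$ ends at the last sweep and avoids the first, and $J$ lies in its top.

The proof is in App. A.

## III. Exact Ward Identity

We work in a rectangle with at most $4W$ legs, where $W$ is large, and set $\Lambda=\ln W$ and $\lambda=\ln\Lambda$. Define

$$P=\tfrac12(1+iM),\quad Q=1-P=P^{\rm T},\quad S_{kl}=\operatorname{sgn}(l-k),\quad T=S\circ M,$$

where $\circ$ is the entrywise product. Splitting $S$ into $O(\Lambda)$ levels of dyadic blocks shows that $\|T\|\lesssim\Lambda$.

### A. Statement and calculus

A *field* is a smooth matrix function $Y(M)$ with $Y=PYQ$. For a symmetric matrix $Y'=PY'Q$, let $\delta$ be the complex-linear derivative given by

$$\delta P=-\delta Q=X:=Q(S\circ Y')P.$$

Let $\mathcal D(Y)$ be the trace of the linear map that sends $Y'$ to the symmetric part of $P(\delta Y)Q$.

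**Proposition 2.** For every field $Y$ and Lipschitz function $F(M)$,

$$|\mathbb E[F\,\Xi(Y)]|\lesssim\mathbb E\big[\|Y+Y^{\rm T}\|_2|\nabla F|\big],\qquad \Xi(Y)=\tfrac i4\operatorname{Tr}TY+\operatorname{Tr}zY+\mathcal D(Y). \tag{3}$$

Here $|\nabla F|$ is the local Lipschitz constant for the Hilbert–Schmidt norm. The proof is in App. B.

A term $Y_1XY_2$ in $P(\delta Y)Q$ contributes to $\mathcal D$ the bracket

$$\{Y_1,Y_2\}=\tfrac12\sum_{kl}S_{kl}\big(Y_{1,kk}Y_{2,ll}-Y_{1,kl}Y_{2,kl}\big). \tag{4}$$

The second term drops out when both arguments are symmetric.

For a diagonal matrix $f$ put $\Gamma_f=PfQ$. A product of blocks is differentiated by the Leibniz rule, with

$$PfP\mapsto\Gamma_fX,\quad QfQ\mapsto-X\Gamma_f,\quad \Gamma_f\mapsto0,\quad QfP\mapsto QfX-XfP. \tag{5}$$

Define the *flow* of a field by $\operatorname{fl}(Y)=\max_J|\operatorname{Tr}1_JY|$, where $J$ runs over arcs. Summation by parts gives

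$$|\{Y_1,Y_2\}|\lesssim\big(\operatorname{fl}(Y_1)+\|Y_1\|_2\big)\|Y_2\|_1,\qquad|\operatorname{Tr}zY|\lesssim\operatorname{fl}(Y). \tag{6}$$

The first bound also holds with the roles of $Y_1$ and $Y_2$ exchanged.

Suppose a field is a fixed product of $P$, $Q$ and bounded diagonal matrices $f$, and let $d=\sum_f\|[M,f]\|_2^2$. If $A$ is $T$ or a constant diagonal matrix, then

$$\|Y\|_2\lesssim\sqrt d,\qquad|\nabla\operatorname{Tr}AY|\lesssim(1+\|A\|)\sqrt d. \tag{7}$$

The first bound follows by commuting the first $P$ through to the last $Q$. For the second, write a variation of $P$ as $[K,P]$. Then $Y$ changes by $[K,Y]$ minus terms in which one $f$ is replaced by $[K,f]$. In each such term, cyclicity of the trace moves the commutator with $f$ onto the remaining factors.

### B. Tail bounds

An event is *overwhelming* if it fails with probability $O(W^{-p})$, for a fixed $p$ as large as needed. All our observables are polynomially bounded in $W$, so such failures can be ignored in expectations.

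**Lemma 3.** Let $\rho(M)\in[0,1]$ be Lipschitz and let $|\zeta|=1$. Suppose that, wherever $\rho>0$,

$$\operatorname{Re}\zeta\Xi(Y)\ge1+C\Lambda\|Y+Y^{\rm T}\|_2|\nabla\rho|$$

with $C$ sufficiently large. Then $\rho<1$ with overwhelming probability.

*Proof.* Take $F=e^{p'\Lambda\rho}-1$ in Eq. (3). This gives $\mathbb E[F\operatorname{Re}\zeta\Xi]\le\frac12\mathbb E[(F+1)1_{\rho>0}\operatorname{Re}\zeta\Xi]$. Hence $\mathbb EF\le\sup|\Xi|$, and Markov's inequality applies. ∎

When we specify $\rho$ below, it is understood to be clipped to $[0,1]$.

## IV. Upper Bound

Let $N_*$ be the maximum of $N(J)$ over arcs, and put $\lambda_*=\ln(\Lambda+N_*)$.

### A. Balance and crossing of chords

Let $\theta_{kl}$ be the total corner weight passed when moving forward from $k$ to $l$. The *balance* of an arc is

$$b(J)=\sum_{k\in J,\ l\notin J}\mu_{kl}(1-2\theta_{kl}).$$

**Lemma 4.** With overwhelming probability the following hold simultaneously.

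(a) For every arc $J$, with $f=1_J$,

$$|b(J)|\lesssim\sqrt{\Lambda(\Lambda+N(J))},\qquad|\operatorname{Tr}T\Gamma_f|\lesssim\Lambda\sqrt{\Lambda+N(J)}+N(J).$$

(b) For every partition into four consecutive arcs, in either orientation,

$$\min\{\mu(I_1,I_3),\mu(I_2,I_4)\}^2\lesssim\mu(I_1,I_2\cup I_3)+\Lambda^2\lambda_*.$$

(c) For every partition into three arcs, $\|M_{AB}M_{BC}\|_1^2\lesssim\lambda_*(N_*+\Lambda^2\lambda_*)$.

*Proof.* (a) We have $4\Gamma_f=f+i[M,f]+MfM$, and therefore

$$(\Gamma_f)_{kk}=\tfrac14\sum_l\mu_{kl}(f_k-f_l). \tag{8}$$

Since $\mathcal D(\Gamma_f)=0$, it follows that $\operatorname{Re}\Xi(\Gamma_f)=b(J)/8$. This real part has gradient $O(\sqrt{N(J)})$. By Eq. (7), the imaginary part has gradient $O(\Lambda\sqrt{N(J)})$.

Apply Lemma 3 with $\rho=\operatorname{Re}\zeta\Xi/\sigma-1$ and a large constant $C_1$. Take $\sigma=C_1\sqrt{\Lambda(\Lambda+N(J))}$ for $\zeta=\pm1$, and $\sqrt\Lambda$ times this for $\zeta=\pm i$.

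(b,c) For a chord $e=(i<j)$ write $\Delta_ef=f_i-f_j$. Equation (8) gives

$$\{\Gamma_f,\Gamma_{f'}\}=\tfrac1{32}\sum\epsilon_{ee'}\mu_e\mu_{e'}\big(\Delta_ef\,\Delta_{e'}f'-\Delta_ef'\,\Delta_{e'}f\big). \tag{9}$$

The sum runs over distinct chords $e=(i,j)$ and $e'=(k,l)$ with $i\le k\le j\le l$. The factor $\epsilon_{ee'}$ is $1$ if they share an endpoint and $2$ otherwise. The expression in parentheses is twice the signed area of a quadrilateral in the $(f,f')$ plane.

Take $f=1_A$, $f'=1_B$ and $Y=PfPf'Q$, so that $\mathcal D(Y)$ is Eq. (9). The points $(f_k,f'_k)$ move once around a triangle, so all terms have the same sign. Thus $\mathcal X=32|\mathcal D(Y)|$ is a weighted count of the crossing pairs that meet all three arcs.

We first show that

$$\|M_{AB}M_{BC}\|_1\lesssim1+\sqrt{\mathcal X\lambda_*}. \tag{10}$$

Order $B$ from $A$ towards $C$, and let $u(b)$ be the weight joining $C$ to the sites of $B$ up to and including $b$. The sites with $u\le1/N_*$ contribute at most $1$ to the trace norm. Divide the others into $O(\lambda_*)$ sets $B_j$ on which $2^{j-1}<u\le2^j$. Then $\mathcal X\ge\sum_j2^{j-1}\mu(A,B_j)$, while $B_j$ contributes at most $[2^j\mu(A,B_j)]^{1/2}$. Cauchy–Schwarz proves Eq. (10).

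The symmetric part of $Y$ is $\frac i4P\Delta Q$, with $\Delta=M_{AB}-M_{BA}$. Hence

$$\operatorname{Re}\Xi=\pm\tfrac1{32}\mathcal X-\tfrac1{64}\operatorname{Tr}T\big[2\Delta+M(M\Delta+\Delta M)\big]-\tfrac1{16}\operatorname{Tr}[z,M]\Delta.$$

Because $M^2=-1$, the non-zero blocks of $M\Delta+\Delta M$ are $\pm M_{AB}M_{BC}$ and its permutations. Consequently

$$\big|\operatorname{Re}\Xi\mp\tfrac1{32}\mathcal X\big|\lesssim\mu(A,B)+\Lambda+\Lambda\sqrt{\mathcal X\lambda_*}. \tag{11}$$

For (b), take $A=I_1$ and $B=I_2\cup I_3$, and let $m$ be the minimum in the statement. Then $\mathcal X\ge m^2$. The function

$$\rho=\sqrt m-C_1[\mu(A,B)+\Lambda^2\lambda_*]^{1/4}$$

has gradient $O(C_1)$. Where it is positive, Eq. (11) gives $\pm\operatorname{Re}\Xi\gtrsim C_1^4[\mu(A,B)+\Lambda^2]$. Since $\|Y+Y^{\rm T}\|_2^2\lesssim\mu(A,B)$, Lemma 3 applies.

For (c), use $\rho=\mathcal X/[C_1(N_*+\Lambda^2\lambda_*)]-1$. Its gradient is bounded, since $|\nabla\mathcal X|^2\lesssim N_*\mathcal X$. Lemma 3 and Eq. (10) give the claim. A union bound over the arcs finishes the proof. ∎

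### B. Chords between adjacent sides

For two adjacent sides and a cut within their union, consider the chords that have both ends on these sides and pass over the cut. Let $N_0$ be the largest total weight obtained in this way.

**Proposition 5.** On the event of Lemma 4,

$$N_0+\min\{\mu(\text{top},\text{bottom}),\mu(\text{left},\text{right})\}\lesssim\Lambda^2\sqrt{\lambda_*}.$$

*Proof.* Put $\kappa=C(N_0+\Lambda^2\lambda_*)^{1/2}$. The minimum in Lemma 4(b) is at most $\kappa$ whenever $I_1\cup I_2\cup I_3$ lies in two adjacent sides. We will show that $N_0\lesssim\kappa\Lambda$, so we may assume $N_0>4\kappa$.

Orient the circle so that $N_0$ is attained for sides $\Sigma_1,\Sigma_2$ at a cut $x$ in $\Sigma_1$. Let $\Sigma_0$ precede $\Sigma_1$. Choose cuts $y_1<y_2<x$ that divide the starting points of these chords into three groups, each of weight at least $N_0/4$.

For $a\le b\le x$, let $K(a,b)$ be the weight joining $[b,x]$ to the part of $\Sigma_0\cup\Sigma_1$ before $a$. The chords counted by $K(y_1,y_2)$ cross the middle group, so $K(y_1,y_2)\le\kappa$.

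If $c$ is the midpoint of $[a,b]$, Lemma 4(b) with $I_2=[a,c]$ and $I_3=[c,b]$ gives

$$\min\{K(a,c),K(c,b)\}\le K(a,b)+\kappa.$$

After $O(\Lambda)$ bisections we find a cut $y\in[y_1,y_2]$ with $K(y,y)\lesssim\kappa\Lambda$.

The chords leaving $J=[y,x]$ are of three kinds:

- Those going forward within $\Sigma_1\cup\Sigma_2$ have weight between $N_0/4$ and $N_0$. Their coefficient in $b(J)$ is at least $\min(2\alpha,1-2\alpha)$.
- Those going backward within $\Sigma_0\cup\Sigma_1$ have weight $K(y,y)$.
- Those going to the opposite side have coefficient zero. They cross the first group, so their weight is at most $\kappa$.

Lemma 4(a) now gives $N_0\lesssim\kappa\Lambda$, and hence $N_0\lesssim\Lambda^2\sqrt{\lambda_*}$.

Finally, apply Lemma 4(b) to the four sides, labeled so that $m=\mu(I_1,I_3)$ is the smaller weight. This gives $m^2\lesssim N_0+m+\Lambda^2\lambda_*$. ∎

### C. Purification of the top side

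Let $v$ be the largest value of $\mathbb EN(\text{top})$ among squares of side at most $W$. We claim that

$$v\lesssim\Lambda^2\sqrt\lambda,\qquad\text{and}\qquad\mathbb EN_*\lesssim\Lambda^2\sqrt\lambda\ \text{ in these squares.} \tag{12}$$

Fix a large integer $k$. Stack $k$ squares of side $w\le W/2k$, separated by single rows, and number them from the top. Let $\mathcal R_i$ be the rectangle reaching down to square $i$, and let $X_i=N(\text{top})$ in $\mathcal R_i$.

An interval $J$ within a side $\Sigma$ satisfies $N(J)\le N(\Sigma)+2N_0$. The values of $N$ for opposite sides differ by at most $2N_0$. Thus

$$N_*\lesssim N_0+N(\text{top})+N(\text{right}). \tag{13}$$

Covering these sides by squares and using Lemma 1 gives $\mathbb EN_*\lesssim\Lambda^3+kv$ in each $\mathcal R_i$. By Jensen's inequality, the bound in Proposition 5 then has mean at most

$$v_0=C_k\Lambda^2\sqrt{\ln(\Lambda+v)}.$$

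Call square $i$ *blocking* if, in isolation, $\mu(\text{top},\text{bottom})\le\mu(\text{left},\text{right})$. These events are independent. By reflection, each has probability at least $1/2$.

In $\mathcal R_i$ we have $X_i\le2N_0+N(\text{bottom})$. Conditioning on square $i$, Lemma 1 and Proposition 5 give $\mathbb E[X_i;\,i\text{ blocking}]\lesssim v_0$. Conditioning on $\mathcal R_i$, the same bound holds for $X_k$ on the event that $i$ is the first blocking square.

For the event that no square blocks, condition on square 1 and use Cauchy–Schwarz with Lemma 1. Altogether,

$$\mathbb EX_k\lesssim kv_0+2^{-k/2}(1+v).$$

The top of any square of side between $4k$ and $W$ is covered by the tops of at most $4k$ such stacks inside it. For $k$ large this yields $v\le C_k'v_0+v/2$. Together with Eq. (13), this proves Eq. (12).

Taking $W=L$ and a square whose top is $A$, Lemma 1 gives the upper bound in the Theorem.

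### D. Steady-state correlations

For two top legs, $\mathbb E\mu_{k,k+d}$ increases when the rectangle is enlarged, by Lemma 1 and Jensen's inequality. Call its limit $p(d)$, and set

$$h(s)=\sum_{1\le d\le s}d\,p(d).$$

Let $k$ lie in the central third of the top of a $W\times W$ square. Average Eq. (12) over all squares of side $\lfloor W/4\rfloor$ whose top contains $k$. Since the weights at $k$ sum to one, we obtain

$$\mathbb E\mu(k,\text{top}^c)\lesssim\frac{\Lambda^3}W,\qquad\sum_{l\ne k}\big[p(|k-l|)-1_{l\in\text{top}}\mathbb E\mu_{kl}\big]\lesssim\frac{\Lambda^3}W. \tag{14}$$

The same argument covers all sites within $2\sqrt W$ of the central third. In particular, $\sum_{d\ge1}p(d)=1/2$ and $\sum_{d>s}p(d)\lesssim s^{-1}\ln^3s$.

Centering a square of side $L$ at an end of $A$ gives $\mathbb EN(A)\ge h(\sqrt L)-o(1)$. It remains to prove

$$h(W)\gtrsim\Lambda^2/\lambda^3. \tag{15}$$

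## V. Lower Bound

We work in the $W\times W$ square, and $o(\cdot)$ refers to $W\to\infty$. The strategy is to show that entanglement accumulated at short distances forces a large chord weight at longer distances.

### A. Response to a smooth twist

Let $I=(x_0,x_0+r]$ be a dyadic interval in the central third of the top, with $W^{1/20}\le r\le W^{1/10}$. Put $a_{kl}=\min(1,|k-l|/r)$ for chords with an end in $I$, and $a_{kl}=0$ otherwise. Define

$$G=\max_x\sum_{k\le x<l}a_{kl}\mu_{kl},\qquad G'=\sum_{a_e\ge\Lambda^{-10}}a_e\mu_e,\qquad D=\max_{|x-x_0|\le\sqrt W}N([x_0,x]).$$

Averaging over the cuts within distance $r$ of $I$ shows that $\sum_ea_e^2\mu_e\lesssim G$.

For $r'\in[r/2,r]$, let $\varphi_k$ rise linearly from $0$ to $2\pi$ on $[x_0,x_0+r']$ and be constant on either side. Set $U=e^{i\varphi}$ and

$$\mathcal N=\sum_{k<l}\mu_{kl}\sin(\varphi_l-\varphi_k).$$

We use the blocks $V=PUP$, $\Gamma=PUQ$ and $\Gamma'=PU^\dagger Q$, together with

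$$Z=\Gamma\Gamma^\dagger=P-VV^\dagger,\qquad Z'=\Gamma'\Gamma'^\dagger=P-V^\dagger V,\qquad\tilde Z=\Gamma^\dagger\Gamma.$$

These three matrices have the same eigenvalues $Z_a\in[0,1]$, and $\sum_aZ_a\lesssim G$. We record three estimates.

- A product of blocks of $U^{\pm1}$ has $\|\cdot\|_2^2\lesssim G$ if it contains one off-diagonal block, and $\|\cdot\|_1\lesssim G$ if it contains two.
- If such a product is a field, its flow is $O(G)$. For $\Gamma$ this follows from Eq. (8). Diagonal blocks are removed by identities such as $V^\dagger\Gamma=U^\dagger\Gamma-\tilde Z$ and summation by parts.
- $|\{\Gamma',\Gamma\}|\lesssim G^2$. In Eq. (9) the quadrilateral is inscribed in a circle, so its area is $O(a_ea_{e'}(a_e+a_{e'}))$. The chords meeting a given $e$ satisfy $\sum a_{e'}\mu_{e'}\lesssim G$.

A *cutoff* to conditions $X_i\le x_i$ is a fixed Lipschitz function $F\in[0,1]$ of $\max_i\sqrt{X_i/x_i}$, equal to $1$ below $1$ and to $0$ above $2$. We write $\langle\cdot\rangle=\mathbb E[F^2\,\cdot\,]$.

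**Proposition 6.**

(a) If $g$ is a sufficiently small constant and $F$ is a cutoff to $G\le g$, then $\langle\mathcal N\rangle\lesssim g+\mathbb P(G>g)$.

(b) Let $1\le g\le\Lambda/\lambda^3$, and let $F$ be a cutoff to

$$G\le g,\qquad G'\le Cg\lambda,\qquad D\le Cg\Lambda,\qquad N_*\le C\Lambda^2\sqrt\lambda. \tag{16}$$

Then the average of $\langle\mathcal N\rangle$ over $r'$ is $o(g\Lambda)$.

In both cases $|\nabla F|\lesssim g^{-1/2}$, so Eq. (3) gives

$$|\langle\Xi(Y)\rangle|\lesssim g^{-1/2}\langle\|Y\|_2^2\rangle^{1/2}. \tag{17}$$

The proof of (b) needs the following estimate, derived in App. C.

**Lemma 7.** Let $\Theta=PTQ$. In case (b), $\langle\|Z'^2\Theta\tilde Z^2\|_2^2\rangle\lesssim g^2\Lambda\lambda^{-1/8}$.

### B. Proof of Proposition 6

For $0<\eta\le4$ define, on the range of $P$,

$$V_\eta^{-1}=V^\dagger(\eta+VV^\dagger)^{-1},\qquad Y_\eta=V_\eta^{-1}\Gamma,\qquad\chi=\frac\eta{1+\eta-Z}.$$

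Let $\chi'$ be the same function of $Z'$, and put $m=\operatorname{Tr}\chi Z^{3/2}$. Thus $m$ counts the eigenvalues within about $\eta$ of $Z=1$. The rules (5) give

$$\mathcal D(Y_\eta)=\eta^{-1}\{\chi'\Gamma',\chi\Gamma\}-\{Y_\eta,Y_\eta\},\qquad\eta\|Y_\eta\|_2^2=\operatorname{Tr}Z\chi(1-\chi). \tag{18}$$

We also have $(1+\eta)\chi=\eta+\chi Z$ and $(1+\eta)Y_\eta=V^\dagger\Gamma+Z'Y_\eta$. In case (b), these identities and Eqs. (6) and (17) imply

$$\operatorname{fl}(Y_\eta)\lesssim G/\sqrt\eta,\qquad|\langle\operatorname{Tr}TY_\eta\rangle|\lesssim g^2/\eta. \tag{19}$$

*Step 1: relation to $\mathcal N$.* Let $T'=UTU^\dagger$. Then $\|T'-T\|_2^2\lesssim G$, $\operatorname{Tr}T'P=-\mathcal N$ and $\operatorname{Tr}TP=0$. Multiply $PUTP=PT'UP$ by $V_\eta^{-1}$ and take the trace. Since $\Gamma'^\dagger V_\eta^{-1}=-\bar Y_\eta$, where the bar denotes complex conjugation,

$$\operatorname{Tr}TY_\eta+\operatorname{Tr}T'\bar Y_\eta=\operatorname{Tr}T'(P-\chi)-\operatorname{Tr}T(P-\chi').$$

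Using $\chi(1-Z)\le\eta$, we obtain

$$\mathcal N=-2(1+\eta)\operatorname{Re}\operatorname{Tr}TY_\eta+O\big(\sqrt G\|Y_\eta\|_2+\Lambda m+\Lambda\eta G\big). \tag{20}$$

In case (a), all $Z_a\le1/2$ on the support of $F$, so we may let $\eta\to0$. Then $m=0$, while $\|Y_0\|_2^2$, $\operatorname{fl}(Y_0)$ and $\mathcal D(Y_0)$ are $O(g)$. The right side of Eq. (3) is $O(\mathbb P(G>g))$. This proves (a).

In case (b), choose $\eta=\tau g/\Lambda$, with $\ln\tau$ uniformly distributed between $\frac1{32}\ln\lambda$ and $\frac1{16}\ln\lambda$. Equations (19) and (20) give

$$\langle\mathcal N\rangle\lesssim\Lambda\langle m\rangle+o(g\Lambda).$$

We must show that $\langle m\rangle=o(g)$ on average over $\tau$ and $r'$.

*Step 2: the Ward identity near $Z=1$.* Expanding the resolvent writes $Y_\eta$ as a combination of $V^\dagger Z^j\Gamma$, $0\le j\le3$, plus $(1+\eta)^{-4}Z'^2Y_\eta\tilde Z^2$. A Vandermonde inversion cancels the polynomial part by a bounded combination of the four fields with $\eta=1,2,3,4$. Equation (19) and Lemma 7 then give

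$$\eta|\langle\operatorname{Tr}TY_\eta\rangle|\lesssim\eta g^2+g^2\sqrt\tau\,\lambda^{-1/16}=o(g^2).$$

Since $\int\chi(1-\chi)\,d\ln\eta\le1$, the average of $\eta\langle\|Y_\eta\|_2^2\rangle$ over $\tau$ is $o(g)$.

Put $\Omega=\chi Z\Gamma$ and $\Omega'=\chi'Z'\Gamma'$. Multiplying Eq. (17) by $\eta$ and using Eq. (18), we find on average over $\tau$ that

$$\langle\{\Omega',\Omega\}\rangle=o(g^2). \tag{21}$$

*Step 3: positivity.* The symmetric matrix $\Gamma$ has a Takagi decomposition $\sum_a\sqrt{Z_a}\,\psi_a\psi_a^{\rm T}$, with $\psi_a$ orthonormal in the range of $P$. It implies $\|\psi_a-U\bar\psi_a\|^2\le2(1-Z_a)$.

Let $\omega_a=\chi_aZ_a^{3/2}$ and $u_k=\sum_a\omega_a|\psi_a(k)|^2$, so that $\sum_ku_k=m$. Since $\chi\sqrt{1-Z}\le\sqrt\eta$,

$$\sum_k|\Omega_{kk}-e^{i\varphi_k}u_k|\lesssim\sqrt\eta\,G.$$

Likewise $\Omega'_{kk}$ is approximated by $e^{-i\varphi_k}u'_k$, with $u'_k\ge0$ and $\sum_ku'_k=m$.

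Both $\Omega$ and $\Omega'$ are traceless, so the first harmonics of $u$ and $u'$ are $O(\sqrt\eta\,G)$. With $x=|\varphi_k-\varphi_l|$, this gives $\sum u'_ku_l\,x\sin x=O(\sqrt\eta\,G^2)$. Therefore

$$2\operatorname{Im}\{\Omega',\Omega\}=\sum_{kl}u'_ku_l\Big(1-\frac x\pi\Big)\sin x+O(\sqrt\eta\,G^2).$$

On $[0,2\pi]$ this kernel is at least $\pi^{-1}\sin^2x$. By Eq. (21), the quantity

$$\mathcal A=\sum_{kl}u'_ku_l\sin^2(\varphi_k-\varphi_l)$$

satisfies $\langle\mathcal A\rangle=o(g^2)$ on average over $\tau$.

*Step 4: averaging over the twist.* There is an angle $\theta$ with $\sum_lu_l\sin^2(\varphi_l-\theta)\le\mathcal A/m$. Fix a small $\varepsilon>0$, and let $E_\pm$ project onto the sites where $|e^{i(\varphi-\theta)}\mp1|\le\varepsilon$.

The operator $iM$ has expectation $1$ in $\psi_a$ and $1-2Z_a$ in $U^\dagger\psi_a$. Subtracting these gives

$$Z_a\lesssim|\psi_a^\dagger E_+ME_-\psi_a|+\varepsilon+\|(1-E_+-E_-)\psi_a\|.$$

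Sum with the weights $\omega_a\le1$ and apply Cauchy–Schwarz. For small $\varepsilon$ the result is

$$m\lesssim\|E_+ME_-\|_2^2+\varepsilon^{-1}\sqrt{\mathcal A}+\eta G.$$

The first term involves only chords with $|\varphi_k-\varphi_l|=\pi+O(\varepsilon)$. A given chord meets this condition for a fraction $O(\varepsilon)$ of the values of $r'$, and only if $a_e\gtrsim1$. The average of that term is thus $O(\varepsilon G)$.

Hence the average of $\langle m\rangle$ is $O(\varepsilon g)+\varepsilon^{-1}o(g)$. Since $\varepsilon$ is arbitrary, (b) follows. ∎

### C. Scaling of the entanglement entropy

Two further facts connect Proposition 6 to the function $h$.

*Short chords make $\mathcal N$ large.* Let $s=W^{1/200}$ and $N_I=r^{-1}\sum(l-k)\mu_{kl}$, summed over the pairs in the first half of $I$ with $0<l-k\le s$. Negative terms in $\mathcal N$ have $a_e\gtrsim1$, so $\mathcal N\ge N_I-CG$.

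Divide this half of $I$ into blocks of length $b=\lceil s^3\rceil$, separated by single sites. Replace $M$ on each block by the matrix of the isolated square below it. By Lemma 1 and Eq. (12), the mean squared Hilbert–Schmidt error per block is $O(\Lambda^3)$. The mean absolute change of $N_I$ is therefore $O(s\Lambda^{3/2}/\sqrt b+s^2/b+sb/r)=o(1)$.

The squares are independent, so the new sum has variance $O(s^2b/r)=o(1)$. Together with Eq. (14), this gives $\mathbb E|N_I-h(s)/2|=o(1)$. Thus

$$\langle\mathcal N\rangle\ge\tfrac12h(s)\,\mathbb P(F=1)-Cg-o(1). \tag{22}$$

*Large values of $G$ make $h(W)$ large.* Let an overbar denote the average over all admissible $I$, weighted by length. For $g$ bounded below we claim

$$\overline{\mathbb P(G>g)}\lesssim\frac{h(W)}{g\Lambda}+o(1). \tag{23}$$

By Eq. (14), we may discard the chords leaving the top, at the cost of halving $g$. For a dyadic interval $J$, let $c(J)$ be $|J|$ times the weight of the chords of length at least $|J|/2$ that have an end in $J$ or in one of its two neighbors. Then $\mathbb E\sum_Jc(J)\lesssim Wh(W)$.

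Moreover, $|I|G\le\sum c(J)$, where the sum runs along the chain of dyadic subintervals of $I$ that shrinks to the maximizing cut. Go through the intervals with $G>g$ from large to small, and select each one that is not on the chain of an earlier selection. The selected chains are disjoint, and the chain of $I$ has total length at most $2|I|$. Hence

$$\sum_{I:\,G>g}|I|\le\frac2g\sum_Jc(J).$$

The admissible intervals have total length of order $W\Lambda$, which proves Eq. (23).

*A logarithmic bound.* Take $g$ to be a small constant. Since $h(s)\ge1/4$ for large $W$, Proposition 6(a) and Eq. (22) force $\mathbb P(G>g)\gtrsim1$ for every $I$. Equation (23) gives $h(W)\gtrsim\Lambda$.

*Iteration.* Now set $g=C_1h(W)/\Lambda$ with $C_1$ large, so that $g\ge1$. We check that all the conditions (16) are likely.

- The first is controlled by Eq. (23), and the last by Eq. (12).
- Summing the definition of $G'$ over dyadic $r$ gives $\overline{\mathbb EG'}\lesssim\lambda h(W)/\Lambda+o(1)$.
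- Let $H(x)$ be the weight of the top-to-top chords over a cut $x$. Up to chords leaving the top, which Eq. (14) controls, $N([x_0,x])\le H(x_0)+H(x)$ and $|b([x_0,x])|=|H(x)-H(x_0)|$. Lemma 4(a) then gives $\mathbb ED\lesssim\mathbb EH(x_0)+\Lambda\lesssim g\Lambda$.

By Markov's inequality, some $I$ has $\mathbb P(F=1)\ge1/2$. If $g\le\Lambda/\lambda^3$, Proposition 6(b) and Eq. (22) yield $h(s)=o(h(W))$. So for all large $W$,

$$\text{either}\quad h(W)\ge\frac{\Lambda^2}{C_1\lambda^3}\qquad\text{or}\qquad h(W)\ge200^2\,h(W^{1/200}).$$

The ratio $q(W)=h(W)\lambda^3/\Lambda^2$ therefore satisfies $q(W)\ge\min\{C_1^{-1},q(W^{1/200})\}$. Iterating down to a fixed bounded range of large $W$, on which $q$ is bounded below, proves Eq. (15). This completes the proof of the Theorem. ∎

## VI. Conclusion and Discussion

For the chain (1) we have shown that $\mathbb E\mathcal S_n=(\ln L)^{2+o(1)}$ for every $n>1$ and every $\alpha$. The von Neumann entropy obeys the same lower bound and is at most $(\ln L)^{3+o(1)}$. Super-logarithmic entanglement under the Born rule is thus established in a microscopic model, and the exponent agrees with the SO($R$) theory.

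The crossing identity behind Eq. (11) also suggests the coefficient, although the following argument is only heuristic. Write $p(d)=a(d)/d^2$ with $a$ slowly varying, factorize the crossing sum, and drop the term containing $M\Delta+\Delta M$. The identity becomes $\frac{\pi^2}2a^2=\int a\,d\ln d$, so that $a\simeq\pi^{-2}\ln d$. A flat entanglement spectrum gives $\mathcal S_1=\pi^2N/24$, hence $\frac1{48}\ln^2L$ per cut. This is the value predicted in Ref. [3].

We have not proved this coefficient, removed the powers of $\ln\ln L$, or removed the extra logarithm in the von Neumann upper bound. The proof uses the special distribution (1), so it does not establish stability under general perturbations or without translation symmetry. It also does not apply to the $S_z$-conserving chain of Ref. [10].

## Appendix A: Locality of the Born Measure

The gates outside $\mathcal R'$ can be commuted into two groups, applied before and after $\mathcal R'$. The later group does not act on the common outputs, so averaging removes it. The earlier group does not act on the common inputs. Since its average is unital, it leaves the other inputs maximally mixed and uncorrelated with them. This proves statement 1 of Lemma 1.

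An averaged gate fixes the Majorana monomials that contain both or neither of $\gamma_j,\gamma_{j+1}$. It annihilates all others, by the symmetry $\vartheta\to\vartheta+\pi$. An averaged sweep therefore retains only the identity and the product of all Majoranas on which it acts.

In the chain, every proper subset of sites is thus maximally mixed after one averaged sweep. This gives statement 1 in that setting. In a rectangle, each row has a fresh maximally mixed input, so its averaged output is maximally mixed whatever the earlier record. This gives statement 3 for rows, and reflection gives it for columns.

The first inequality in statement 2 follows from concavity of $\operatorname{Tr}(1+M_{JJ}^2)$. For the second, bring the matrix $M'_{JJ}$ of the isolated $\mathcal R'$ to normal form. Let $\hat n$ count the modes that differ from their more likely occupation. In the state of $\mathcal R'$, it is a sum of independent Bernoulli variables with total mean at most $N'(J)/4$. In any state,

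$$N(J)\le2\big(|J|-\|M_{JJ}\|_1\big)\le2+8\langle\hat n\rangle,$$

where the brackets here denote the quantum expectation. Squaring and using statement 1 finishes the proof.

## Appendix B: Derivation of the Ward Identity

The vectors $u$ for which $\gamma(u)=\sum u_k\gamma_k$ annihilates the state form the range of $P$. Initially this space is spanned by the columns $e_k+ie_{1-k}$ of a matrix $\Psi_0$. Each gate acts on it by $e^{\vartheta\mathsf J}$ in the $(j,j+1)$ plane, where $\mathsf J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$.

The final frame $\Psi$ is holomorphic in the angles. Their Born density is proportional to

$$\det(\Psi^\dagger\Psi)^{1/2}\prod|\sin\vartheta|^{2\alpha-2}.$$

**A holomorphic vector field.** Fix a symmetric $\ell\times\ell$ matrix $A$, and put $Y=\Psi A\Psi^{\rm T}$ at each stage of the circuit. At a given gate, label the two sites $1,2$, and let $Y^-$ and $Y^+$ be the values before and after it. Then

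$$S\circ Y^+=e^{\vartheta\mathsf J}(S\circ Y^-)e^{-\vartheta\mathsf J}+(Y^+_{12}-Y^-_{12})\mathsf J.$$

Initially, $(S\circ Y)\Psi_0=\Psi_0B_A$ with $B_A=A+S\circ A$. Define a vector field by $\xi_A\vartheta=Y^+_{12}-Y^-_{12}$ at every gate. Induction over the gates gives

$$\xi_A\Psi=(S\circ Y)\Psi-\Psi B_A,\qquad\xi_AP=Q(S\circ Y)P.$$

Direct calculation shows that $\cot\vartheta\;\xi_A\vartheta=Y^+_{22}-Y^-_{11}$ and $\partial_\vartheta\xi_A\vartheta=Y^+_{22}-Y^+_{11}$. The gate therefore contributes

$$\alpha(Y^+_{22}-Y^-_{11})+Y^-_{11}-Y^+_{11}$$

to the divergence with respect to $\prod d\nu$. These terms telescope. Let $\hat z$ equal $\alpha$ on the left and right sides and $0$ elsewhere. Using $A_{kk}=-Y_{1-k,1-k}$, their sum is

$$\sum_{k>0}(k+\hat z_k)Y_{kk}+\sum_{k\le0}(1-k+\hat z_k)Y_{kk}. \tag{B1}$$

The determinant adds

$$\tfrac12\operatorname{Tr}P(S\circ Y)+\tfrac12\sum_{k\le0}Y_{kk}. \tag{B2}$$

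**State-dependent fields.** Now let $Y$ be a symmetric field. Take $A=\Psi^+Y\Psi^{+\rm T}$, where $\Psi^+=(\Psi^\dagger\Psi)^{-1}\Psi^\dagger$. The divergence acquires the trace of the map $A'\mapsto\xi_{A'}A$. We have

$$\xi_{A'}\Psi^+=B_{A'}\Psi^+-\Psi^+(S\circ Y')P.$$

Using $P_{kk}=1/2$ and $\operatorname{Tr}Y=0$, the terms containing $B_{A'}$, $S\circ Y'$ and $\delta Y$ contribute respectively

$$-2\sum_{k\le0}(1-k)Y_{kk},\qquad-\sum_kkY_{kk}-\operatorname{Tr}P(S\circ Y),\qquad\mathcal D(Y). \tag{B3}$$

The sum of Eqs. (B1)–(B3) is

$$\operatorname{Tr}zY-\tfrac12\operatorname{Tr}P(S\circ Y)+\mathcal D(Y)=\Xi(Y).$$

Integration by parts gives $\mathbb E[F\Xi]=-\mathbb E[\xi_AF]$. Since $\|\xi_AP\|_2\le\|Y\|_2$, Eq. (3) follows. For a general field, apply this to its symmetric part.

**Boundary terms.** At a zero of $\sin\vartheta$, the component $\xi_A\vartheta$ vanishes linearly. The flux through a circle of radius $\epsilon$ is thus $O(\epsilon^{2\alpha})$.

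To treat large $|\operatorname{Im}\vartheta|$, let $\psi$ be the unnormalized final state and $u$ a unit annihilating vector. Let $\psi'$ and $u'$ be their counterparts at an intermediate stage. Anticommutation gives

$$2u'_j\psi=\gamma(u)K_{\rm later}\gamma_j\psi'.$$

Hence $\|\psi\|^2|\xi_A\vartheta|\le C(\ell,Y)\prod e^{|\operatorname{Im}\vartheta|}$. This is integrable against $\prod d\nu$ because $\alpha<1/2$, so smooth cutoffs at infinity can be removed.

## Appendix C: Proof of Lemma 7

Put $\bar N=\Lambda^2\sqrt\lambda$ and $\bar D=g\Lambda$. We first prove the one-sided bound

$$\mathcal J:=\langle\|\Theta\tilde Z^2\|_2^2\rangle\lesssim g\Lambda^2\lambda^{-1/4}. \tag{C1}$$

### 1. An auxiliary norm

For a vector $v$ let $\|v\|_*^2=\sum_l(1+N([x_0,l]))|v_l|^2$. For a matrix, sum this over its columns. Let $\Pi,\Pi'\in\{P,Q\}$ and $\Pi'v=0$. Then the map

$$x\in\operatorname{ran}\Pi\ \longmapsto\ (1-\Pi)\big[S\circ(xv^\dagger)\big]\Pi' \tag{C2}$$

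has Hilbert–Schmidt norm $O(\|v\|_*)$.

Indeed, column $l$ of $S\circ(xv^\dagger)$ is $\bar v_lS_lx$, where $S_l=\operatorname{diag}_k(S_{kl})$. We may subtract $S_{x_0}$ from $S_l$ because $v^\dagger\Pi'=0$. Finally, $\|[P,S_l-S_{x_0}]\|_2^2\lesssim1+N([x_0,l])$.

Let $\beta$ be the weight joining $I$ to the legs farther than $\sqrt W$ from $x_0$. By Sec. IV D, $\mathbb E\beta\lesssim W^{-1/4}$. A product $A$ of blocks of $U^{\pm1}$ that contains an off-diagonal block equals $P1_I$ or $Q1_I$ times a bounded matrix. The analogous statement holds on the right. So on the support of $F$,

$$\|A\|_*^2\lesssim g\bar D+\bar N\beta.$$

Terms with $\beta$ are multiplied only by powers of $\Lambda$. They are negligible in expectation, and we omit them below.

### 2. The one-sided bound

Apply Eq. (17) to

$$Y=\Theta\tilde Z^4=\Theta\Gamma^\dagger E,\qquad E=\Gamma\tilde Z^3.$$

The matrix $E$ is symmetric, and $\operatorname{Tr}TY=\|\Theta\tilde Z^2\|_2^2$. The $z$ term and the right side of Eq. (17) are $O(\Lambda g)$. It remains to estimate $\mathcal D(Y)$.

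The derivative of $\Theta$ is $-2iP(S\circ X)Q$. For each column $v$ of $\tilde Z^2$, its contribution is the trace of a product containing the map (C2) and its adjoint. The total is $O(\|\tilde Z^2\|_*^2)=O(g\bar D)$.

Differentiating any $\Gamma^\dagger$ other than the first gives brackets between a matrix of trace norm $O(\Lambda g)$ and one of flow $O(g)$. These are $O(\Lambda g^2)$.

The first $\Gamma^\dagger$ gives

$$\{\Theta U^\dagger-\Theta\Gamma^\dagger,E\}-\{\Theta,V^\dagger E\}. \tag{C3}$$

We split this into three parts, according to the two terms of Eq. (4).

**(i) The diagonals of $\Theta U^\dagger$ and $\Theta$.** The matrices $E$ and $V^\dagger E$ are traceless, so partial sums may start at $x_0$. Also, $\operatorname{Tr}f\Theta$ is the complex conjugate of $\operatorname{Tr}T\Gamma_f$. Lemma 4(a) and summation by parts bound this part by $O(g\Lambda\sqrt{\bar D})$.

**(ii) The diagonal of $\Theta\Gamma^\dagger$.** Let $f$ be the indicator of an arc. We claim that, with overwhelming probability on the support of $F$,

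$$|\Xi(Pf\Gamma)|+|\Xi(PfE)|\lesssim\sigma:=\sqrt{\Lambda\bar Ng}. \tag{C4}$$

Both fields have Hilbert–Schmidt norm $O(\sqrt g)$. Their $\Xi$ have gradient $O(\bar N\sqrt g)$, for the following reasons:

- The $T$ and $z$ terms are covered by Eq. (7).
- In $\{\Gamma_f,\Gamma\}$, a diagonal of $\ell^1$ norm $O(\bar N)$ and gradient $O(\sqrt{\bar N})$ is paired with a flow of size $O(g)$ and gradient $O(\sqrt g)$.
- In every other bracket, a flow of size $O(\bar N)$ and gradient $O(\sqrt{\bar N})$ is paired with a matrix of trace norm $O(g)$ and trace-norm gradient $O(\sqrt g)$. The second term of Eq. (4) has gradient $O(\sqrt{\bar N})$.

Lemma 3 now gives Eq. (C4). Here we take $\rho$ to be the clipped function $\operatorname{Re}\zeta\Xi/(C_1\sigma)-1$, multiplied by a cutoff that equals one on the support of $F$.

Next, for another arc indicator $f'$, expanding $P$ and $Q$ gives

$$8\operatorname{Tr}f'Pf\Gamma=\sum_{kl}\mu_{kl}f'_k(f_k+f_l)(U_k-U_l)+i\operatorname{Tr}f'MfMUM.$$

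The sum is $O(G)$, since only chords over the ends of the two arcs survive. The matrix $U$ is a combination of arc indicators with bounded total coefficient. The last trace thus reduces to terms $\operatorname{Tr}M_{AB}M_{BC}M_{CA}$. Those with a repeated block vanish by antisymmetry, and Lemma 4(c) bounds the others by $O(\Lambda\lambda)$.

Hence $\operatorname{fl}(Pf\Gamma)\lesssim\Lambda\lambda$. The same holds for $Pf\Gamma U^\dagger Q=Pf\Gamma U^\dagger-PfZ$. By Eq. (6), every term of $\Xi(PfE)$ other than $\{\Gamma_f,E\}$ is then $O(g\Lambda\lambda)$. Equation (C4) gives

$$|\{\Gamma_f,E\}|\lesssim\sigma+g\Lambda\lambda. \tag{C5}$$

Define $\Phi^A_k=\sum_lS_{kl}A_{ll}$ and the symmetric form $\mathcal E(f,f')=\sum_e\mu_e\Delta_ef\,\Delta_ef'$. For a symmetric field $A$ we have $8\{\Gamma_f,A\}=\mathcal E(f,\Phi^A)$.

The part to be estimated is $\frac12\operatorname{Tr}\Phi^E\Theta\Gamma^\dagger$. The function $\Phi^E$ is a combination of arc indicators with total coefficient $O(g)$. For each indicator, $\operatorname{Tr}f\Theta\Gamma^\dagger$ is the conjugate of $\operatorname{Tr}TPf\Gamma$, which by Eq. (C4) equals $4i\{\Gamma_f,\Gamma\}+O(\sigma)$. This part is therefore

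$$O\big(g\sigma+|\mathcal E(\Phi^E,\overline{\Phi^\Gamma})|\big).$$

By Eq. (8), $\Phi^\Gamma$ is a combination of arc indicators with total coefficient $O(G')$, plus a function bounded by $O(\Lambda^{-10}\bar N)$. The latter contributes $O(g\bar N^2\Lambda^{-10})$. Applying Eq. (C5) to the former bounds part (ii) by $O(g\lambda(\sigma+g\Lambda\lambda))$.

**(iii) The off-diagonal terms.** Up to $O(\Lambda g)$, these equal $-\frac12\sum_{kl}S_{kl}\Theta_{kl}E'_{kl}$, where $E'=EU^\dagger-V^\dagger E$. The conjugate of this sum is a constant times $\operatorname{Tr}TY''$, with $Y''=P(S\circ\bar E')Q$.

Apply Eq. (17) to $Y''$. Its $z$ term is $O(\sqrt{g\bar N})$. Differentiating a projector in $\bar E'$ produces a map

$$Y'\longmapsto P\big[S\circ(A_1XA_2)\big]Q,$$

in which at least one of $A_1,A_2$ contains two off-diagonal blocks. After transposing if necessary, this is $A_2$. We can then write $A_2=\sum_jv_jv_j'^{\rm T}$ with $Qv_j=0$, $\sum\|v_j\|_*^2\lesssim g\bar D$ and $\sum\|v'_j\|^2\lesssim g$.

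For each $j$ the map is a composition of two maps:

- $Y'\mapsto Q(S\circ Y')v_j$ is an adjoint of (C2), so it has Hilbert–Schmidt norm $O(\|v_j\|_*)$.
- $x\mapsto P[S\circ(A_1xv_j'^{\rm T})]Q$, defined on the range of $Q$, has Hilbert–Schmidt norm $O(\sqrt{\bar N}\|v'_j\|)$. This follows from $\|PS_lA_1Q\|_2^2\lesssim\bar N$.

Thus $\mathcal D(Y'')$, and with it the expectation of part (iii), is $O(g\sqrt{\bar D\bar N})$.

Collecting all contributions,

$$\mathcal J\lesssim g^2\Lambda\lambda^2+g\lambda\sqrt{\Lambda\bar Ng}.$$

For $g\le\Lambda/\lambda^3$ this is Eq. (C1). Replacing $U$ by $U^\dagger$ and transposing gives the same bound for $\langle\|Z'^2\Theta\|_2^2\rangle$.

### 3. The two-sided bound

Apply Eq. (17) to $Y=Z'^4\Theta\tilde Z^4$, for which $\operatorname{Tr}TY=\|Z'^2\Theta\tilde Z^2\|_2^2$. Differentiating $\Theta$ contributes $O(\|Z'^4\|_1\|\tilde Z^4\|_1)=O(g^2)$.

Every other bracket pairs a flow of size $O(g)$ with a matrix containing $\Theta\tilde Z^4$ or $Z'^4\Theta$. The trace norm of that matrix is $O(\sqrt g\,\|\Theta\tilde Z^2\|_2)$ or $O(\sqrt g\,\|Z'^2\Theta\|_2)$. The $z$ term and the right side of Eq. (17) obey the same bounds as these brackets. By Cauchy–Schwarz and Eq. (C1),

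$$\langle\|Z'^2\Theta\tilde Z^2\|_2^2\rangle\lesssim g^2+g^{3/2}\big(g\Lambda^2\lambda^{-1/4}\big)^{1/2}\lesssim g^2\Lambda\lambda^{-1/8}.\qquad∎$$
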